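# Stability of gapped phases without frustration-freeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove stability of the spectral gap for translation-invariant, finite-range spin Hamiltonians that need not be commuting, free or frustration-free. In one dimension, a gapped ground state is stable under all weak local perturbations if and only if it is the only translation-invariant ground state. In particular, the Haldane gap of the spin-1 Heisenberg chain is stable. In any dimension, we prove stability for Hamiltonians whose ground state lies in a commuting-projector topological phase, possibly after stacking with another state, provided low-energy defects are pointlike and massive. For invertible phases and the toric-code phase we obtain necessary and sufficient conditions. No local gap is assumed.

## 1. Introduction and results

### Previous work

Bravyi, Hastings and Michalakis [1,2] proved that commuting-projector Hamiltonians with topological order have a stable gap. Michalakis and Zwolak [3] extended this to frustration-free Hamiltonians with a local gap and local topological order. Nachtergaele, Sims and Young [4] proved the corresponding bulk theorem in infinite volume. Other results treat parent Hamiltonians of matrix product states [5], free fermions [6], and stabilizer LDPC codes [7]. Each starts from a frustration-free or free Hamiltonian, and a generic gapped Hamiltonian is neither.

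The recent proof of the Haldane gap on even rings [8], and its extensions [9], do reach frustrated models. They require a Hermitian spatial transfer matrix and a model-specific finite-size estimate. Tasaki [10] proved that the spin-1 Heisenberg chain has only one translation-invariant ground state. Uniqueness among all ground states is recorded as open in [11].

We address the question behind these works: which gapped Hamiltonians are stable?

### Setting

Let $\mathfrak A$ be the C\*-algebra of finite-dimensional spins on $\mathbb Z^d$. Write $A_x$ for the translate of $A$ by $x$, and abbreviate "translation-invariant" to TI. Let $\Lambda_r=[-r,r]^d$, and let $E_r$ be the normalized partial trace onto $\Lambda_r$. The *almost local* algebra $\mathcal A$ consists of the operators for which every norm
$$\|A\|_k=\|A\|+\sup_{r\ge0}(1+r)^k\|A-E_rA\|$$
is finite. An *interaction* $V=\sum_xV^x$ is a family of self-adjoint $V^x\in\mathcal A$ for which every $|V|_k=\sup_x\|(V^x)_{-x}\|_k$ is finite. It is *finite* if it has finitely many nonzero terms.

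Throughout, $H=\sum_xh_x$ is TI and has finite range, and $\omega$ is a TI gapped ground state. This means that on the GNS space $(\mathcal H,\Omega)$ the Hamiltonian, also written $H$, satisfies
$$H\Omega=0,\qquad H\ge\Delta(1-P_\Omega),\qquad \Delta>0,$$
where $P_\Omega$ projects onto $\Omega$. The representation is faithful and irreducible. Put $\mathcal L=\{B\in\mathcal A:B\Omega=0\}$.

**Definition.** $(H,\omega)$ is *stable* if there are $k$ and $J>0$ such that, for every finite interaction with $|V|_k\le J$, the operator $H+V$ has a simple lowest eigenvalue and a gap of at least $\Delta/2$.

This is bulk stability in the sense of [4]. The threshold does not depend on the number of terms. The perturbation need not have any symmetry, and the exponentially decaying perturbations of [2] are included. Section 3 passes to infinite $V$.

### One dimension

**Theorem 1.** For $d=1$ the following are equivalent:

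- (a) $\omega$ is the only TI ground state.
- (b) $\omega$ is the only ground state.
- (c) $(H,\omega)$ is stable.

If they hold, all sufficiently long periodic rings have a unique ground state and a uniformly positive gap. Among TI chains of any fixed range, those whose ground state is unique and gapped form an open set.

**Corollary 2.** The infinite spin-1 Heisenberg antiferromagnetic chain has exactly one ground state. Its gap is stable, and it is uniformly gapped on all long rings, even or odd.

*Proof.* By [8], long even rings have a unique ground state and a uniform gap. A limit of these states is a TI gapped ground state. By [10], condition (a) holds. ∎

### Any dimension

Write $A(t)=e^{itH}Ae^{-itH}$. The *energy transfer* of $A$ is the Fourier support of $t\mapsto A(t)$, where a component $e^{i\lambda t}$ raises the energy by $\lambda$. Transfers add under multiplication. We say that $A\in\mathcal A$ *lowers the energy by more than $\varepsilon$* if its transfer is a compact subset of $(-\infty,-\varepsilon)$. For $\varepsilon=0$ we call $A$ *lowering*.

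A state $\rho$ is an *$\varepsilon$-ground state* if $\rho(A^*A)=0$ whenever $A$ lowers the energy by more than $\varepsilon$. The $0$-ground states are exactly the ground states [12, Prop. 5.3.19].

Fix a real Schwartz function $f$ with $\int f=1$ and Fourier support in $(-\Delta/4,\Delta/4)$. Following Kitaev [13], put
$$\bar A=\int f(t)A(t)\,dt,\qquad \hat h=\bar h-\omega(h)\in\mathcal L .$$
A state is *localized* if $\sum_x\rho(B_x^*B_x)<\infty$ for all $B\in\mathcal L$. Informally, it has finitely many defects. Its *energy* is $\sum_x\rho(\hat h_x)$.

A *commuting model* consists of commuting translates $q_x$ of a local projector and a state $\omega_0$ with $\omega_0(q_x)=0$. With $P_\Lambda=\prod_{x\in\Lambda}(1-q_x)$, we require the topological order condition of [2, Cor. 1]: for some $\ell$,
$$P_{\Lambda_{r+\ell}}AP_{\Lambda_{r+\ell}}=\omega_0(A)P_{\Lambda_{r+\ell}}\quad\text{for all $r$ and all $A$ supported in }\Lambda_r.\tag{1}$$

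We say $\omega$ is *of commuting type* if $\omega\otimes\omega'=\omega_0\circ\alpha$. Here $\omega'$ is a TI state of an auxiliary spin system, and $\alpha$ is an automorphism that commutes with translations, with $\alpha^{\pm1}$ continuous on the almost local algebra. We call $\omega$ *invertible* if $\omega_0$ can be taken to be a product state.

This condition concerns only the phase of $\omega$. It imposes no form on $H$. The auxiliary factor is included to accommodate chiral states.

**Theorem 3.** Let $\omega$ be of commuting type. Then $(H,\omega)$ is stable if both of the following hold:

- (i) For some $\varepsilon>0$, every $\varepsilon$-ground state is localized.
- (ii) For some $m>0$, every localized state disjoint from $\omega$ has energy at least $m$.

"Disjoint" means that the GNS representation contains no copy of $\mathcal H$. Thus (ii) says that anyons have positive mass.

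**Theorem 4.**

1. If $\omega$ is invertible, then $(H,\omega)$ is stable if and only if $\omega$ is the only $\varepsilon$-ground state for some $\varepsilon>0$.
2. If $d=2$ and $\omega_0$ is the toric code, possibly tensored with a product state, then $(H,\omega)$ is stable if and only if (i) holds.

**Proposition 5.** In $d=2$, condition (a) of Theorem 1 does not imply stability, even when $\omega$ is a product state.

The proofs use compactness and give no explicit threshold. For $d\ge2$ our statements concern the bulk gap, not the splitting on a torus.

## 2. Tools

Constants $C$ may change from line to line. The notation $O(r^{-\infty})$ means decay faster than any power.

**Locality.** We use the following standard consequence of Lieb–Robinson bounds [14]. For each $k$ there are $k',p$ such that evolution under a possibly time-dependent interaction $G$ obeys
$$\|A(t)\|_k\le C(1+|t|)^p\|A\|_{k'},\tag{2}$$
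with $C$ depending only on $k$, $d$ and a bound on $|G|_{k'}$. To estimate the tail at radius $r$, truncate $G$ and $A$ at range $\sqrt r$. For $|t|\le c\sqrt r$, apply the finite-range bound and Duhamel's formula. For larger $|t|$, use the trivial bound.

These estimates are unchanged by a passive ancilla. Also, if generators converge term by term and are bounded in all the norms, their evolutions converge.

It follows that $\bar A-\omega(A)\in\mathcal L$ for $A\in\mathcal A$. So a stationary state that vanishes on all self-adjoint elements of $\mathcal L$ equals $\omega$. Moreover $\sum_x[\hat h_x,A]=[H,A]$, so $HA\Omega=\sum_x\hat h_xA\Omega$.

**Counting lowering operators.** A *column* is a bounded map $\mathbf A=(A_i):\mathcal H\to\mathcal H\otimes\ell^2$ with components in $\mathfrak A$. Its support and transfer are those of its components. The next lemma adapts an argument of Buchholz [15].

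**Lemma 6.** Let $\mathbf A$ have norm at most $M$ and transfer in $[-E,-\gamma]$, where $\gamma>0$. Let $r\ge1$. Suppose that for every $u\ge0$, $\mathbf A$ is within $M(1+u)^{-d-1}$ of a column supported in $\Lambda_{r+u}$. Then every finite sum of distinct translates satisfies
$$Q:=\sum_z\mathbf A_z^*\mathbf A_z\le CM^2r^d\gamma^{-1}(1+E/\Delta)\,H .$$

*Proof.* Let $a,b$ label the components of all the translates. Then
$$\|Q\phi\|^2=\sum_{a,b}\langle A_bA_a\phi,A_aA_b\phi\rangle+\sum_{a,b}\langle A_a\phi,[A_a,A_b^*]A_b\phi\rangle .$$
By Cauchy–Schwarz, the first sum is at most $\sum_a\langle A_a\phi,QA_a\phi\rangle$.

The $(z,z')$ block of the matrix $[A_a,A_b^*]$ is $\mathbf A_z\mathbf A_{z'}^*-(\mathbf A_{z'}^*\otimes1)(\mathbf A_z\otimes1)$, where the two columns use separate copies of $\ell^2$. This expression is bounded by twice the product of the column norms, and it vanishes for disjoint supports. The Schur test therefore bounds the second sum by $\kappa\langle\phi,Q\phi\rangle$, with $\kappa=CM^2r^d$.

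Let $g(\lambda)$ be the norm of $Q$ compressed to energies at most $\lambda$. We have shown
$$g(\lambda)^2\le(g(\lambda-\gamma)+\kappa)\,g(\lambda).$$
Since $g=0$ below $\gamma$, induction gives $g(\lambda)\le\kappa\lambda/\gamma$.

Let $F_j$ project onto the nonzero energies in $[jE,(j+1)E)$. The operator $Q$ kills $\Omega$ and couples only equal or adjacent blocks. Hence
$$Q\le3\sum_jg((j+1)E)F_j\le3\kappa\gamma^{-1}(1+E/\Delta)H.\qquad∎$$

## 3. Stability is equivalent to a Peierls inequality

**Proposition 7.** $(H,\omega)$ is stable if and only if there are $k,C$ such that
$$X\le C|X|_k\,H\quad\text{for every finite interaction $X$ with all }X^x\in\mathcal L.\tag{P}$$

The proof of sufficiency is the continuity argument of [2], with (P) replacing the commuting-projector structure. The main work of this paper is to prove (P).

*Proof.* Assume stability. For $0\le s\le J/|X|_k$, the operator $H-sX$ has $0$ as an eigenvalue. Its lowest eigenvalue is therefore either $0$ or at most $-\Delta/2$. By continuity it stays $0$, which gives (P).

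Now assume (P). Let $H_s=H+sV$, and suppose that it has a simple ground state and gap at least $\Delta/2$ for $s\in[0,s_*]$, where $s_*\le1$. Using the dynamics of $H_s$, define
$$D_s=\int f(t)\int_0^tV(u)\,du\,dt,\qquad \partial_sU_s=iD_sU_s,\quad U_0=1.$$
Then $V+i[H_s,D_s]=\bar V$. In particular the commutator is bounded, and $U_s$ preserves the domain of $H$. The operator $G_s=U_s^*H_sU_s$ satisfies
$$\partial_sG_s=\sum_xU_s^*\,\overline{V^x}\,U_s .$$

By the choice of $f$, each summand commutes with the ground-state projector of $G_s$. First-order perturbation theory shows that this projector is constant, so it equals $P_\Omega$. Integrating gives $G_s=H+X_s+c_s$, where $c_s$ is a scalar and every $X_s^x$ lies in $\mathcal L$.

Two applications of (2) give $|X_s|_k\le C|V|_{k'}$ for a suitable $k'$, provided $|V|_{k'}\le1$. By (P),
$$G_s-c_s\ge(1-C|V|_{k'})H.\tag{3}$$
For small $|V|_{k'}$, the gap on $[0,s_*]$ is thus at least $3\Delta/4$. The gap is continuous in $s$ because $V$ is bounded. It therefore never reaches $\Delta/2$ on $[0,1]$. ∎

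**Infinite perturbations.** Apply the construction to the restrictions $V_\Lambda$ of a small interaction $V$. By Section 2, the automorphisms $A\mapsto U_1^*AU_1$ converge as $\Lambda\uparrow\mathbb Z^d$ to an automorphism $\beta$. It obeys (2), and it commutes with translations if $V$ is TI. The state $\omega_V=\omega\circ\beta$ is a gapped ground state of $H+V$, because the inequality
$$\omega_V(A^*[H+V,A])\ge\tfrac\Delta2\big(\omega_V(A^*A)-|\omega_V(A)|^2\big)$$
is inherited from finite $\Lambda$.

The pair $(H+V,\omega_V)$ also satisfies (P). Suppose $Y$ is a finite interaction with $\omega_V((Y^x)^2)=0$ for all $x$. Then $\beta(Y^x)\in\mathcal L$, so (P) and (3) give $\beta(Y)\le C|Y|_{k''}(G_1-c_1)$. Evaluate this on $U_1^*AU_1\Omega$ with $A$ local, and let $\Lambda\uparrow\mathbb Z^d$. The result is
$$\omega_V(A^*YA)\le C|Y|_{k''}\,\omega_V(A^*[H+V,A]).$$

**Lemma 8.** If (P) holds, $\omega$ is the only TI ground state.

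*Proof.* A TI ground state $\rho$ minimizes the energy density [12, Thm. 6.2.58], so $\rho(h)=\omega(h)$. For a cube $\Lambda$, the state $\rho|_\Lambda\otimes\omega|_{\Lambda^c}$ is a density matrix on $\mathcal H$ with energy $O(|\partial\Lambda|)$. Apply (P) to $\pm\sum_{x\in\Lambda}X_x$, with $X\in\mathcal L$ self-adjoint. Dividing by $|\Lambda|$ and taking the limit gives $\rho(X)=0$. Ground states are stationary, so $\rho=\omega$. ∎

## 4. Proof of Theorem 1

Assume (a). We construct an operator that exchanges a long interval between two copies of the chain while nearly conserving energy. If the second copy starts in $\Omega$ and is excited by the exchange, the first copy must lose energy. Lemma 6 bounds how often this can happen.

### 4.1 A swap that nearly conserves energy

Matsui [16], building on Hastings's area law, proved that a gapped ground state of a finite-range chain has the split property. For our pure state this says that $\mathcal H=\mathcal H_{\le x}\otimes\mathcal H_{>x}$, with the half-chain algebras acting on the respective factors.

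On $\mathcal H\otimes\mathcal H$, put $H_2=H\otimes1+1\otimes H$ and $\Omega_2=\Omega\otimes\Omega$. Let $F$ exchange the two copies, and let $\sigma_x$ exchange only the two copies of $\mathcal H_{\le x}$. The use of partial swaps follows an idea of Kitaev about invertible states. The number $c=\langle\Omega_2,\sigma_x\Omega_2\rangle$ is the purity of the half-chain density matrix, so $c>0$. Using the dynamics of $H_2$, define
$$T_x=c^{-1}\bar\sigma_x,\qquad W_x=\sigma_xT_x,\qquad M_x=T_x^2=W_x^*W_x.$$
The operator $T_x$ is self-adjoint and has transfer in $[-\Delta/4,\Delta/4]$. The gap gives $T_x\Omega_2=\Omega_2$. All three operators commute with $F$.

We claim that the $W_x$ are translates of one almost local operator. Swapping a half-chain changes the doubled interaction only by a local term $v_x$ at the cut. By irreducibility, $\sigma_xH_2\sigma_x=H_2+v_x+\text{const}$. Hence $\sigma_x\sigma_x(t)$ equals $e^{it(H_2+v_x)}e^{-itH_2}$ up to a phase. This is a time-ordered exponential of $v_x(t)$, so by (2) its almost local norms grow at most polynomially in $t$. Integrating against $f$ proves the claim.

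### 4.2 Lowering operators detect deviations from $\omega$

**Lemma 9.** There is a constant $C_0$ with the following property. For each $\eta>0$ there are $\gamma>0$, $r_0$, and operators $K^{(r)}=\mathbf A^{(r)*}\mathbf A^{(r)}$ for $r\ge r_0$, such that
$$|\langle\phi,A\phi\rangle-\omega(A)|^2\le C_0\|A\|^2\big(3\eta+\langle\phi,K^{(r)}\phi\rangle\big)\tag{4}$$
for all unit vectors $\phi$ and all $A$ supported in $\Lambda_r$. The column $\mathbf A^{(r)}$ has transfer in $[-2r^2,-\gamma]$. Uniformly in $r$, it is bounded and lies within $O(u^{-\infty})$ of a column supported in $\Lambda_{3r+u}$.

*Proof.* Take $x\in[-3r,-2r]$ and $y\in[2r,3r]$, and put
$$S=T_xT_y=W_x^*\,\sigma_x\sigma_y\,W_y .$$
The middle factor swaps the finite interval $(x,y]$. So $S$ is localized in $\Lambda_{3r}$ with uniform rapidly decaying tails. Its transfer lies in $[-\Delta/2,\Delta/2]$.

We may assume $\|A\|\le1$ and $\omega(A)=0$. Uniformly as $r\to\infty$,
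$$S^*(1\otimes A)S=M_x(A\otimes1)M_y+o(1).\tag{5}$$
Indeed, $T_x$ asymptotically commutes with $1\otimes A$. Conjugation by $\sigma_y$ acts asymptotically as conjugation by $F$ on $M_x(1\otimes A)$. Finally, $W_y$ asymptotically commutes with the result.

Define the column
$$R_{xy}\phi=\big(1\otimes\mathbf 1_{[\Delta,r^2]}(H)\big)S(\phi\otimes\Omega),$$
regarding the second copy as the index space. The second copy gains energy between $\Delta$ and $r^2$, while the total changes by at most $\Delta/2$. So $R_{xy}$ has transfer in $[-r^2-\Delta/2,-\Delta/2]$.

Let $\Phi=\phi\otimes\Omega$. Since $\|[1\otimes H,S]\|\le Cr$, the part of $S\Phi$ whose second-copy energy exceeds $r^2$ has norm $O(1/r)$. Since $P_\Omega AP_\Omega=0$, the expectation in $\Phi$ of the left side of (5) is $O(\|R_{xy}\phi\|+1/r)$.

The expectation of $M_x(A\otimes1)M_y$ differs from $\langle\phi,A\phi\rangle$ by at most $C\|(M_x-1)\Phi\|+C\|(M_y-1)\Phi\|$. Put $a=(\mathrm{id}\otimes\omega)((M_0-1)^2)$, so that $\omega(a)=0$. We obtain
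$$|\langle\phi,A\phi\rangle|^2\le C\langle\phi,(a_x+a_y+R_{xy}^*R_{xy})\phi\rangle+o(1).\tag{6}$$

We now use (a). Let $Y$ range over finite sums of terms $B^*B$ with $B$ lowering. The compact sets
$$\{\rho\text{ a TI state}:\rho(a-Y)\ge\eta\}$$
are directed downwards. A state in all of them would vanish on every $Y$. It would thus be a TI ground state, hence $\omega$, contradicting $\omega(a)=0$. So one of the sets is empty.

For that $Y$ and some integer $n$,
$$\frac1n\sum_{x=1}^na_x\le\eta+\frac1n\sum_{x=1}^nY_x.\tag{7}$$
Otherwise, translation averages of states violating (7) would have a limit point in the empty set.

For $r\ge n$, average (6) over $n$ consecutive values of $x$ and $n$ consecutive values of $y$, and apply (7) twice. Let $K^{(r)}$ be the average of $Y_x+Y_y+R_{xy}^*R_{xy}$. Taking $r_0$ large absorbs the $o(1)$ term. ∎

### 4.3 Removing the additive error

**Lemma 10.** For each $k\ge1$ one can choose $\eta$ so that, with $r_j=4^jr_0$,
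$$B^*B\le C\|B\|_k^2\sum_{j\ge0}r_j^{-k}K^{(r_j)}\qquad\text{for all }B\in\mathcal L.\tag{8}$$

*Proof.* Set $\theta=4^{-k}$, and choose $\eta$ with $4C_0\eta=\theta^4$. Let $\Pi_j=\exp(-K^{(r_j)}/\eta)$. Then
$$\Pi_j\Omega=\Omega,\qquad \Pi_jK^{(r_j)}\Pi_j\le\eta,\qquad(1-\Pi_j)^2\le K^{(r_j)}/\eta.$$
Put $B'=E_{r_j}B$. For a unit vector $\phi$, apply (4) to $B'^*B'$ and the normalization of $\Pi_j\phi$. This gives $\|B'\Pi_j\phi\|^2\le\|B'\Omega\|^2+\theta^2\|B\|^2$. Since $B\Omega=0$,
$$\|B\Pi_j\|\le\theta\|B\|+2\|B-E_{r_j}B\|.\tag{9}$$

The operators $B^{[j]}=B\Pi_0\cdots\Pi_{j-1}$ also lie in $\mathcal L$. For $i<j$ we have $r_j-3r_i\ge r_j/4$. The localization in Lemma 9 therefore gives
$$\|B^{[j]}-E_{r_j}B^{[j]}\|\le C\theta^j\|B\|_k.$$
Applying (9) inductively yields $\|B^{[j]}\|\le C(1+j)\theta^j\|B\|_k$. Consequently
$$B=\sum_{j\ge0}B^{[j]}(1-\Pi_j),$$
and Cauchy–Schwarz gives (8). ∎

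### 4.4 The equivalences and openness

Take $k=4$. Lemma 6 gives $\sum_z(K^{(r)})_z\le Cr^3H$, and $\sum_jr_j^{-1}$ converges. So (8) implies
$$\sum_z(B^z)^*B^z\le C\sup_z\|(B^z)_{-z}\|_4^2\,H$$
for every finite family $B^z\in\mathcal L$.

For self-adjoint $X\in\mathcal L$, let $B=(X^2)^{1/4}$. Then $X\le B^*B$ and $B\Omega=0$. For positive operators, $\|Y^{1/4}-Z^{1/4}\|\le\|Y-Z\|^{1/4}$. It follows that $B\in\mathcal L$ and $\|B\|_4^2\le C\|X\|_{16}$. This proves (P), and hence (c).

Every ground state vanishes on every $K^{(r)}$. By (8) it vanishes on $\mathcal L$, so it equals $\omega$. This proves (b).

Clearly (b) implies (a). Proposition 7 and Lemma 8 show that (c) implies (a).

If $V$ is small, TI and of finite range, Section 3 shows that $\omega_V$ is a TI gapped ground state satisfying (P). By the equivalences it is the only ground state of $H+V$. This proves openness.

### 4.5 Rings

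Take $k=16$ in Lemma 10, with the corresponding $\gamma$. Let $\phi$ be a unit eigenvector on the ring of length $L$, with energy less than $\gamma/2$ above the lowest. We place almost local operators on the ring by truncating them at radius $L/3$ around their centre. For any choice of origin, $\rho(A)=\langle\phi,E_{L/3}(A)\phi\rangle$ is a state of $\mathfrak A$.

For $r_j\le L/20$, write $\mathbf A^{(r_j)}=\int g(t)\mathbf A^{(r_j)}(t)\,dt$. We can choose the filter $g$ to pass only transfers below $-\gamma/2$, with $|g(t)|\le C_pL^2(1+|t|)^{-p}$ for every $p$. By Lieb–Robinson bounds, replacing the infinite dynamics by the ring dynamics changes this integral by $O(L^{-\infty})$. After the replacement it annihilates $\phi$. Thus $\rho(K^{(r_j)})=O(L^{-\infty})$.

The remaining $K^{(r_j)}$ are uniformly bounded, so (8) gives
$$\rho(B^*B)\le C\|B\|_{16}^2L^{-16}\qquad(B\in\mathcal L).$$

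Let $A$ have norm one and support within radius $L^{1/4}$. Then $B=\bar A-\omega(A)$ has $\|B\|_{16}\le CL^4$. Also $\rho(\bar A)=\rho(A)+O(L^{-\infty})$, because $\phi$ is an eigenvector. Hence $|\rho(A)-\omega(A)|=O(L^{-4})$.

Let $\phi'$ be a second such eigenvector, and put $\Phi=\phi\otimes\phi'$. By the last estimate, every fixed almost local $b$ with $b\Omega_2=0$ satisfies $\|b_y\Phi\|=O(L^{-2})$, uniformly in $y$.

Let $s_y$ swap the two copies of site $y$. Since $W_y\Omega_2=\sigma_y\Omega_2$, we may take $b_y=s_{y+1}W_{y+1}-W_y$. Telescoping $s_1\cdots s_yW_y\Phi$ once around the ring gives
$$\|FW_0\Phi-W_0\Phi\|=O(1/L),$$
where $F$ now exchanges the two rings. Multiply by $W_0^*$ and use $\|(M_0-1)\Phi\|\to0$. This gives $\|F\Phi-\Phi\|\to0$, so
$$|\langle\phi,\phi'\rangle|^2=\langle\Phi,F\Phi\rangle\to1.$$
For large $L$, the two eigenvectors cannot be orthogonal. The ring therefore has a unique ground state and gap at least $\gamma/2$. ∎

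## 5. Proof of Theorem 3

If (P) fails, there are states whose energy per defect tends to zero. We take a limit of these states as seen from a typical defect. The construction is modelled on the particle weights of Buchholz, Porrmann and Stein [17].

### 5.1 Preparations

Write $\tilde\Omega=\Omega\otimes\Omega'$, acting in $\mathcal H\otimes\mathcal H'$, and let $\tilde{\mathcal L}$ be its almost local annihilators. We identify $q_x$ with $\alpha^{-1}(q_x)$. In Sections 5 and 6, supports of operators on the combined system are measured after applying $\alpha$.

By (1), $P_{\mathbb Z^d}$ is the projector onto $\tilde\Omega$. In particular the combined representation is irreducible, and $\omega'$ is pure.

As in [2], every self-adjoint $X\in\tilde{\mathcal L}$ can be decomposed as
$$X=\sum_{r\ge0}X^{(r)},\qquad X^{(r)}P_{\Lambda_r}=0,\qquad\|X^{(r)}\|\le C_p\|X\|_{k(p)}(1+r)^{-p}\quad\text{for all }p,\tag{10}$$
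where $X^{(r)}$ is self-adjoint and supported in $\Lambda_{r+O(1)}$.

To see this, let $X'$ be the truncation of $X$ to $\Lambda_{r-\ell}$, taken to be zero for $r<\ell$. By (1), $\|X'P_{\Lambda_r}\|=\|X'\tilde\Omega\|\le\|X-X'\|$. So $(1-P_{\Lambda_r})X'(1-P_{\Lambda_r})$ is within $3\|X-X'\|$ of $X$. Successive differences give (10). In particular,
$$\pm X^{(r)}\le\|X^{(r)}\|\sum_{x\in\Lambda_r}q_x.\tag{11}$$

Define
$$n=(\mathrm{id}\otimes\omega')(q_0),\qquad n'=(\omega\otimes\mathrm{id})(q_0),\qquad\tilde h=\hat h\otimes1+1\otimes n'.$$
Applying $\mathrm{id}\otimes\omega'$ to (11) has two consequences. First, (P) is equivalent to
$$N:=\sum_xn_x\le CH.\tag{12}$$
Second, $\rho$ is localized exactly when $\sum_x\rho(n_x)<\infty$. Here we also use $n^{1/2}\in\mathcal L$.

Let $\Delta'=\min(\Delta,1)$. If $\xi\in\mathcal H\otimes\mathcal H'$ is orthogonal to $\tilde\Omega$ and $P_{\Lambda^c}\xi=\xi$ for a finite set $\Lambda$, then
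$$\sum_y\langle\xi,\tilde h_y\xi\rangle\ge\Delta'\|\xi\|^2.\tag{13}$$
Indeed, compressing $\sum_yq_y\ge1-P_{\tilde\Omega}$ to $\Omega\otimes\mathcal H'$ gives $\sum_yn'_y\ge1-P_{\Omega'}$. Together with the gap of $H$, this proves $\sum_y\tilde h_y\ge\Delta'(1-P_{\tilde\Omega})$ on vectors $A\tilde\Omega$ with $A$ local. The projector $P_{\Lambda^c}$ preserves this dense set of vectors. On its range the form is bounded, by (11). This proves (13).

### 5.2 The limiting representation

Suppose (12) fails. Local excitations of $\Omega$ form a core for $H$, so there are such vectors $\phi_j$ with
$$\langle\phi_j,N\phi_j\rangle=1,\qquad\langle\phi_j,H\phi_j\rangle\to0.$$
For $X\in\tilde{\mathcal L}\cap\tilde{\mathcal L}^*$, take the following limit along a fixed free ultrafilter:
$$w(X)=\lim_j\sum_x\langle\phi_j\otimes\Omega',X_x\,\phi_j\otimes\Omega'\rangle .$$
By (10) and (11), $|w(X)|\le C\|X\|_k$ for some $k$. The functional $w$ is positive and TI, and
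$$w(q_0)=1,\qquad w(\tilde h)=0,\qquad w(A^*A\otimes1)=0\ \text{ for lowering }A.\tag{14}$$
The last identity follows from Lemma 6.

Give $\mathcal L$ the inner product $\langle B|B'\rangle=w(B^*B'\otimes1)$, divide out the null vectors, and complete. The resulting space $\mathcal K$ carries a representation $\pi(A)|B\rangle=|AB\rangle$ of $\mathfrak A$.

We extend this construction to the combined system. For $B\in\tilde{\mathcal L}$ and an orthonormal basis $(e_i)$ of $\mathcal H'$, write $B(\phi\otimes\Omega')=\sum_iB^i\phi\otimes e_i$. Each $B^i$ lies in $\mathcal L$. The finite truncations of this column converge in norm and have uniform tail bounds, so they converge in every almost local norm. Hence
$$|B\rangle=\sum_i|B^i\rangle\otimes e_i\in\mathcal K\otimes\mathcal H'$$
is well defined. It satisfies $\langle B|A|B'\rangle=w(B^*AB')$ for almost local $A$, and therefore $A|B\rangle=|AB\rangle$.

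### 5.3 The limit has finitely many defects

We claim that on $\mathcal K\otimes\mathcal H'$,
$$P_{\Lambda^c}\to1\quad\text{strongly as }\Lambda\uparrow\mathbb Z^d.\tag{15}$$
The limiting projector commutes with every local operator. Since $\omega'$ is pure, it has the form $Z\otimes1$, with $Z$ commuting with $\pi(\mathfrak A)$.

Suppose $Z\ne1$. Time smoothing shows that elements with compact transfer are dense in $\mathcal L$ in every almost local norm. So $\zeta=(1-Z)|B\rangle\ne0$ for one such $B$. By (14), there is an $E$ such that $\zeta$ is annihilated by every operator lowering the energy by more than $E$.

If $\zeta$ does not define an $\varepsilon$-ground state, some $A$ lowering the energy by more than $\varepsilon$ has $\pi(A)\zeta\ne0$. This new vector has the same property with $E-\varepsilon$ in place of $E$. After finitely many steps we obtain a nonzero $\varepsilon$-ground vector $\zeta'$ in the range of $1-Z$.

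By (i), its state is localized. Therefore
$$\|(1-P_{\Lambda^c})(\zeta'\otimes\Omega')\|^2\le\sum_{x\notin\Lambda}\langle\zeta',\pi(n_x)\zeta'\rangle\to0.$$
This says $Z\zeta'=\zeta'$, a contradiction. So (15) holds.

### 5.4 A defect with arbitrarily small energy

For a large cube $\Lambda$, put
$$\xi=P_{\Lambda^c}\,|1-P_\Lambda\rangle .$$
Then $P_\Lambda\xi=0$. Also $q_y\xi=0$ for $y\notin\Lambda$, and $q_y\xi=P_{\Lambda^c}|q_y\rangle$ for $y\in\Lambda$. Thus
$$\langle\xi,q_y\xi\rangle\le\mathbf 1_\Lambda(y).\tag{16}$$

*The squared norm is extensive.* By (15), we can choose $s$ with $\|P_{\Lambda_s^c}|q_0\rangle\|^2\ge1/2$. The commuting projectors $G_y=q_yP_{(\Lambda_s+y)^c}$ satisfy $G_yG_{y'}=0$ unless $y'\in\Lambda_s+y$. Hence $\sum_yG_y\le|\Lambda_s|$. Whenever $\Lambda_s+y\subset\Lambda$, translation invariance of $w$ gives $\|G_y\xi\|^2\ge1/2$. It follows that, for some $c>0$ and all large cubes,
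$$\|\xi\|^2\ge c|\Lambda|.\tag{17}$$

*The energy is subextensive.* Let $X$ be the $r$-th term of the decomposition (10) of $\tilde h$. Put $e=1-P_{\Lambda_r}$, so that $X=eXe$. For $y$ deep inside $\Lambda$, we have $e_y\xi=P_{\Lambda^c}|e_y\rangle$. By (15) and translation invariance, the distance from this vector to $|e_y\rangle$ tends to zero uniformly as $\mathrm{dist}(y,\Lambda^c)\to\infty$. For such $y$, therefore, $\langle\xi,X_y\xi\rangle\to w(X)$.

For every $y$, (11) and (16) give
$$|\langle\xi,X_y\xi\rangle|\le\|X\|\,|(\Lambda_r+y)\cap\Lambda|.$$
This controls the boundary terms and justifies summing over $r$. We conclude that
$$|\Lambda|^{-1}\sum_y\langle\xi,\tilde h_y\xi\rangle\longrightarrow w(\tilde h)=0.\tag{18}$$

Finally, split $\mathcal K$ into a multiple of $\mathcal H$ and a representation disjoint from it. Write $\xi=\xi_1+\xi_2$ accordingly. Inequality (13) applies to each component of $\xi_1$, since $P_\Lambda\xi_1=0$. If $\xi_2\ne0$, it defines a localized state of $\mathfrak A$ disjoint from $\omega$, and (ii) applies. Since $n'\ge0$,
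$$\sum_y\langle\xi,\tilde h_y\xi\rangle\ge\min(\Delta',m)\,\|\xi\|^2.$$
This contradicts (17) and (18). So (12) holds, and Proposition 7 gives stability. ∎

## 6. Proofs of Theorem 4 and Proposition 5

In this section $\omega_0$ is a product state or the toric code, with the usual projectors $q_x$. Call a state $\mu$ of the combined system *finite* if $\sum_x\mu(q_x)<\infty$. For self-adjoint $X\in\tilde{\mathcal L}$, write $\mu[X]=\sum_y\mu(X_y)$.

### 6.1 Condition (ii) is automatic

In the product case, every finite state is a density matrix on $\mathcal H\otimes\mathcal H'$. So every localized state is a density matrix on $\mathcal H$, and (ii) is vacuous.

For the toric code, a finite set of violated checks, together with the values of any spare spins, determines a pure state. Pauli strings move violations and cancel them in pairs. The representation of a finite state is therefore a direct sum of copies of the four charge sectors [18]. The neutral sector is $\mathcal H\otimes\mathcal H'$.

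Let $\mu$ be a vector state in a charged sector, obtained by applying a local operator to a state created by Pauli strings running vertically to infinity. Create two such excitations at horizontal distance $z$. The resulting state $\nu_z$ is neutral, so it is given by a local excitation of $\tilde\Omega$. It is orthogonal to $\tilde\Omega$.

The toric code has no correlations between separated squares. So $\nu_z$ agrees with the appropriate translate of $\mu$ within distance $z/3$ of each excitation. By (10) and (11),
$$\nu_z[X]\to2\mu[X]\qquad(z\to\infty).\tag{19}$$

The vectors used here are dense in the form norm of $\sum_xq_x$, which controls $\mu[X]$ by (11). Taking $X=\tilde h$ and using (13), we get $\mu[\tilde h]\ge\Delta'/2$ for every finite state with no neutral component. Applying this to $\rho\otimes\omega'$ proves (ii).

Theorem 3 now gives both "if" statements of Theorem 4.

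### 6.2 Stability implies (i)

Assume stability, so that $H\ge cN$ for some $c>0$. Then every finite state satisfies
$$\mu[\hat h\otimes1]\ge c\,\mu[n\otimes1].\tag{20}$$
This holds directly in the neutral sector, and by (19) in the others.

Let $\rho$ be an $\varepsilon$-ground state, and put $\tilde\rho=\rho\otimes\omega'$. We first show that a local channel extracts at most energy $\varepsilon$ from it. Let $A_i$ be its Kraus operators, and evolve them by $H\otimes1$. The function
$$g(t)=e^{i\varepsilon t}\sum_i\tilde\rho(A_i^*A_i(t))$$
has bounded derivatives, $|g|\le1$, $g(0)=1$, and only nonnegative frequencies. It therefore extends analytically to the upper half-plane with modulus at most one. Differentiating at $0$ along the imaginary axis gives
$$\sum_i\tilde\rho(A_i^*[H\otimes1,A_i])\ge-\varepsilon.\tag{21}$$

Fix $\Lambda=\Lambda_R$. Let $\mu_{\rm out}$ be obtained from $\tilde\rho$ by erasing the violations inside $\Lambda$. Let $\mu_{\rm in}$ be obtained by erasing those outside.

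For product spins, erasing means resetting them. For the toric code, measure the relevant checks and apply Pauli strings on the same side of $\partial\Lambda$. Inside, leave any net charge at a corner. Outside, move the violations beyond a large cube and take a weak-\* limit point.

Thus $\mu_{\rm out}$ results from a local channel, and $\mu_{\rm in}$ is finite. Each agrees with $\tilde\rho$ on its untouched side, up to a boundary layer of fixed width. Neither increases the expectation of any $q_x$, except at the corner.

Decompose $\hat h_y\otimes1$ and $n_y\otimes1$ using (10). On terms supported well inside $\Lambda$, the functionals $\tilde\rho-\mu_{\rm out}$, $\mu_{\rm in}$ and $\tilde\rho$ agree. On terms supported well outside, the first two vanish. By (11), the remaining terms contribute at most a constant times
$$b_R=1+\sum_x(1+\mathrm{dist}(x,\partial\Lambda_R))^{-d-2}\rho(n_x).$$
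Put $\mathcal N(R)=\sum_{x\in\Lambda_R}\rho(n_x)$. Equations (21) and (20) give
$$\varepsilon\ \ge\ \sum_y(\tilde\rho-\mu_{\rm out})(\hat h_y\otimes1)\ \ge\ \mu_{\rm in}[\hat h\otimes1]-Cb_R\ \ge\ c\,\mathcal N(R)-C'b_R .$$
Averaging over $R\in[L,2L]$ yields
$$\mathcal N(L)\le C+C\,\mathcal N(3L)/L.$$
Start from $\mathcal N(L)=O(L^d)$ and apply this inequality $d$ times. It follows that $\mathcal N$ is bounded, so $\rho$ is localized.

In the invertible case, $\rho$ is then a density matrix on $\mathcal H$. Take $\varepsilon<\Delta$. The vectors $A^*\Omega$, with $A$ lowering the energy by more than $\varepsilon$, are dense in $\Omega^\perp$. They are all orthogonal to the support of $\rho$. Hence $\rho=\omega$, and Theorem 4 is proved. ∎

### 6.3 Proof of Proposition 5

Törmä [19] constructed a one-dimensional cellular automaton with a quiescent blank symbol and two further properties. Its only invariant measure is concentrated on the all-blank configuration. It is not nilpotent, so it has a bi-infinite space-time diagram that is not all blank.

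Let $H$ be the classical Hamiltonian on $\mathbb Z^2$ that charges one unit for each violation of the update rule. Let $\omega$ be the all-blank product state.

Any nontrivial finite modification of this configuration violates the rule in its first nonblank row. So $\omega$ has gap at least one.

A TI ground state has zero energy density. Its distribution on a row is therefore invariant under the automaton, which forces the state to be $\omega$.

A nonblank space-time diagram gives another ground state, hence another $\varepsilon$-ground state for every $\varepsilon>0$. By Theorem 4, $(H,\omega)$ is unstable. ∎
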